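# Distance Labels with Stretch O(k) under Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distance labeling tolerates vertex failures if the distance between two vertices, after some others are deleted, can be estimated from the labels of the two vertices and of the deleted ones. Without failures, the best stretch for labels of about $n^{1/k}$ bits is $\Theta(k)$. With vertex failures, the best stretch known was $O(k^6)$. We close this gap. Every undirected graph with polynomially bounded edge lengths has labels of $\widetilde O(f^6n^{1/k})$ bits that give stretch $O(k)$ under any $f$ vertex failures, and they can be computed in randomized polynomial time.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices and positive edge lengths. A *distance labeling* assigns a string to each vertex, so that $d_G(s,t)$ can be estimated from the strings of $s$ and $t$ alone. It has *stretch* $\sigma$ if the estimate always lies between $d_G(s,t)$ and $\sigma\, d_G(s,t)$. The notion is due to Peleg [Pel00]. Thorup and Zwick [TZ05] obtain stretch $2k-1$ with $\widetilde O(n^{1/k})$ bits, and stretch $\Omega(k)$ is necessary at this size. In this introduction, edge lengths are polynomially bounded.

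**Fault tolerant labels.** Courcelle and Twigg [CT07] considered queries that also name a set $F$ of at most $f$ failures. The decoder sees only the labels of $s$, $t$ and the members of $F$, and has to estimate $d_{G-F}(s,t)$. There are two variants.

(A) **Edge failures.** Deleting $f$ edges cuts a tree into at most $f+1$ pieces, and the known distance labelings rely on this.

(B) **Vertex failures.** One failure may remove $n-1$ edges and shatter a tree. This variant contains the first, since edges can be subdivided. Even for connectivity, labels of size $\mathrm{poly}(f,\log n)$ are recent [PPP24, LPS25].

We ask whether the failure-free trade-off between stretch and size survives vertex failures, at a cost polynomial in $f$.

**Previous work.** For edge failures, Chechik *et al.* [CLPR12] gave a centralized data structure, or *oracle*, with stretch $O(kf)$. Dory and Parter [DP21] obtained labels with this stretch, and asked for stretch independent of $f$. Haeupler, Long, Roeyskoe and Saranurak [HLRS26] achieved $O(k^4)$, or $O(k^3)$ with exponential construction time. For a constant number of edge failures in unweighted graphs, Bilò *et al.* [BCC+24] gave an oracle with stretch $3+\varepsilon$ and slightly subquadratic space.

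For vertex failures, the approximate oracles of Duan, Gu and Ren [DGR21] use superquadratic space. The work closest to ours is by Long [Lon26], who obtained compact oracles and labels with stretch $O(k^6)$.

**Reliable spanners.** A spanner is *reliable* if, after any attack, all vertices outside a small *damaged set* keep their short paths [BDMS13]. Har-Peled, Mendel and Oláh [HMO21] build such spanners for general metrics. Covers reduce their problem to a single scale, where the metric can be treated as uniform. There they use constellations of stars with random centers, or expanders, in which the damage is confined to a small *shadow* of the attack. They do not consider labels or oracles, and their spanners may join any two points by an edge.

| failures | stretch | size | ref |
|---|---|---|---|
| **Labels** | | | |
| none | $2k-1$ | $\widetilde O(n^{1/k})$ | [TZ05] |
| edges | $O(kf)$ | $\widetilde O(\sqrt f\,n^{1/k})$ | [DP21, LPS25] |
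| edges | $O(k^4)$ | $\widetilde O(f^4n^{1/k})$ | [HLRS26] |
| vertices | $O(k^6)$ | $f^3n^{1/k}\log^{O(k)}n$ | [Lon26] |
| vertices and edges | $O(k)$ | $\widetilde O(f^6n^{1/k})$ | Theorem 5.5, Corollary 5.6 |
| **Oracles** | | | |
| vertices | $O(k^6)$ | $\widetilde O(f^2n^{1+1/k})$ | [Lon26] |
| vertices | $O(k)$ | $\widetilde O(f^4n^{1+1/k})$ | Corollary 5.7 |

*Table 1.1: Old and new bounds. The notation $\widetilde O$ hides a fixed power of $\log n$.*

## Our results

We construct labels with stretch $O(k)$ under vertex failures; see Table 1.1. The stretch is optimal up to a constant factor (Remark 5.8). Our exponent of $f$ is larger than in the earlier work, but it is an absolute constant. Thus $n^{\Theta(1/k)}$ failures cost only a constant factor in stretch, compared with no failures at all. For $k=\log n$ we get stretch $O(\log n)$ with $\widetilde O(f^6)$ bits.

**Technique.** As in [HMO21], we work at one scale at a time, treat nearby points as a uniform metric, and give up on a small shadow. This suits labels because a small shadow can be written down: the label of $x$ lists the vertices that the failure of $x$ may damage. The shortest surviving path is cut at the listed vertices. It remains to handle pieces whose interiors are undamaged.

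**Constellations inside a graph.** Each vertex in a set of *terminals* sends a path to a random center, and nearby terminals have a fair chance of choosing the same center. These paths must lie in $G$, so we keep them from piling up by putting prices on the vertices. Sampling by price gives a smaller set of terminals, and repeating gives a hierarchy with $O(k)$ levels. Nearby undamaged terminals of one level stay connected with stretch $O(k)$. See Sections 3 and 4.1.

**Climbing in two steps.** The endpoints of a piece may be damaged, and they must be connected to the highest level on the piece. Going up one level at a time would lose another factor of $k$. Instead, we consider the first level at which some failure $x$ is close to the endpoint. Below that level nothing nearby has failed, and a cover certifies this. Above it, either the paths going up from the vicinity of $x$ cannot all be blocked, or they have a small bottleneck. A bottleneck is listed in the label of $x$, so the piece would already have been cut there. See Section 4.2 and Lemma 5.2.

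**Borrowed tools.** Hierarchies of fractional, length-constrained cuts are the basis of [HLRS26], and our prices play the role of such cuts. Distributions that decay exponentially with distance are used in this context in [HRG22]. Guessing a set that contains two given vertices and avoids the failures is the method of [DK11]. Decoding by a shortest path computation on the vertices named in the labels appears in [ACGP16] and [HLRS26].

**Efficient construction.** The construction takes expected polynomial time, with real arithmetic and exponentials counted at unit cost. The labels never underestimate a distance. With probability at least $1-1/n$, they have the stated stretch on all queries simultaneously.

## 2. Preliminaries

### 2.1. Graphs and labels

Edges have lengths $\ell(e)\in[1,W]$, and $\Phi=nW$ bounds the spread. We assume that $G$ is connected, as components can be labeled separately, and that $n$ exceeds a suitable constant. A path may consist of a single vertex.

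**Definition 2.1.** A *query* is a triple $(s,t,F)$ with $F\subseteq V$, $|F|\le f$ and $s,t\in V\setminus F$. An *$f$-failure labeling with stretch $\sigma$* has a decoder that, for every query, reads only the labels of $F\cup\{s,t\}$ and returns a value in $[\,d_{G-F}(s,t),\ \sigma\, d_{G-F}(s,t)\,]$.

Throughout, $1\le f\le n$, and $\kappa$ is an integer with $13\le\kappa=O(\log n)$. We put
$$N=n^{1/\kappa}\qquad\text{and}\qquad \omega=N^{-13}\ge 1/n .$$
At the end, $\kappa$ is set to a constant multiple of $k$.

### 2.2. Covers

**Lemma 2.2** ([AP90]). *Given an $n$-point metric space and $\rho>0$, one can compute in polynomial time a family of subsets, called clusters, such that every ball of radius $\rho$ is contained in a cluster, every cluster has diameter at most $4\kappa\rho$, and every point is in at most $2\kappa N$ clusters.*

We call this a *cover of radius $\rho$*. For a disconnected graph, we apply it to each component.

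### 2.3. Miscellaneous

The *overlap* of two distributions is $\mathrm{ov}(\mu,\nu)=\sum_c\min(\mu(c),\nu(c))$. It equals the largest probability, over all couplings, that the two samples coincide. The next lemma is standard, and is proved in Appendix A.

**Lemma 2.3.** *Given at most $n$ distributions on a set of size at most $n$, one can assign to each a sketch of $\widetilde O(1/\omega)$ bits, with a rule for when two sketches match, such that the following holds. If the overlap is at least $\omega$, the sketches match. If the sketches match, the overlap is at least $\omega/8$.*

For a vector $y$ indexed by vertices, and a path $R$, let $y(R)=\sum_{v\in R}y(v)$. We use the following lemma twice. Its proof is deferred to Section 6.

**Lemma 2.4** (Pricing). *Let $U\subseteq V$ and $\beta,\Delta>0$. Suppose that a rule assigns to each $y\in\mathbb R_{\ge0}^U$ a load vector $\lambda(y)\in[0,2n]^U$ with $\langle y,\lambda(y)\rangle\le\beta$. Using $\tau=\lceil 2n(2n+\Delta)^2/\Delta^2\rceil$ calls to the rule, one can find $y^1,\dots,y^\tau\in\mathbb R_{\ge0}^U$ such that*

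*(i) their average $\bar y$ satisfies $\|\bar y\|_1\le2\beta/\Delta$, and*

*(ii) the average of $\lambda(y^1),\dots,\lambda(y^\tau)$ is at most $2\Delta$ in every coordinate.*

## 3. Reliable constellations for a single scale

Until Section 5.2, fix a scale $r\ge1$ and a set $X\subseteq V$ of vertices that are assumed not to fail. A set $F$ is *admissible* if $|F|\le f$ and $F\cap X=\emptyset$.

A *price vector* is a vector $y\in\mathbb R^V_{\ge0}$ that vanishes on $X$. It gives each edge $uv$ the cost
$$\ell(uv)/r+y(u)+y(v).$$
Let $d_y$ be the shortest path metric of these costs. A path of cost $c$ has length at most $cr$.

### 3.1. Random centers

Let $T\subseteq V$ be a nonempty set of *terminals*. For $u,c\in T$, let
$$p_{y,u}(c)=\frac{N^{-d_y(u,c)}}{Z_y(u)},\qquad\text{where}\qquad Z_y(u)=\sum_{c\in T}N^{-d_y(u,c)}\ge1 .$$
The *$y$-ray* of $u$ is a random path: pick a *center* $c$ from $p_{y,u}$, and take a fixed cheapest path from $u$ to $c$.

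**Claim 3.1.** *For every price vector $y$ and all $u,v\in T$:*

*(i) the expected cost of the $y$-ray of $u$ is at most $\kappa$;*

*(ii) its cost exceeds $3\kappa$ with probability at most $n^{-2}$;*

*(iii) $\mathrm{ov}(p_{y,u},p_{y,v})\ge N^{-d_y(u,v)}$.*

*Proof.* The entropy of $p_{y,u}$ equals $\mathbb E[d_y(u,c)]\ln N+\ln Z_y(u)$, and is at most $\ln n=\kappa\ln N$. This gives (i). A center at distance more than $3\kappa$ has probability at most $N^{-3\kappa}=n^{-3}$, which gives (ii).

For (iii), assume by symmetry that $Z_y(u)\ge Z_y(v)$. The triangle inequality gives $p_{y,v}(c)\ge N^{-d_y(u,v)}p_{y,u}(c)$. The same lower bound holds for $p_{y,u}(c)$, and we sum over $c$. ∎

### 3.2. The shadow of a failure

**Construction.** Let $\Delta\ge1$. For $v\notin X$, let $\lambda(y)_v$ be the sum, over $u\in T$, of the expected number of edges of the $y$-ray of $u$ that are incident to $v$. This is at most $2n$. The product $\langle y,\lambda(y)\rangle$ is the part of the total expected cost of the rays that comes from prices. By Claim 3.1(i), it is at most $\kappa|T|$. Apply Lemma 2.4 with $U=V\setminus X$ and $\beta=\kappa|T|$, to get $y^1,\dots,y^\tau$ and their average $\bar y$.

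The *ray* of $u$ is its $y^\theta$-ray, for a uniformly random $\theta\in\{1,\dots,\tau\}$. Let $\mu_u$ be the distribution of its center. Give each terminal $u$ the sketch of $\mu_u$ from Lemma 2.3. For $x\notin X$, let
$$q_x(u)=\Bigl\lfloor \frac{64f}{\omega}\,\Pr[\text{the ray of }u\text{ contains }x]\Bigr\rfloor .$$
The *shadow* of $x$ is $\{u\in T: q_x(u)>0\}$. An admissible set $F$ *damages* $u$ if $\sum_{x\in F}q_x(u)\ge f$. A damaged terminal lies in the shadow of some member of $F$.

**Analysis.**

**Lemma 3.2.** *We have $\|\bar y\|_1\le2\kappa|T|/\Delta$. For every admissible $F$ and all $u,v\in T$:*

*(A) Every shadow has size at most $192f\Delta/\omega$, and $F$ damages at most $192|F|\Delta/\omega$ terminals.*

*(B) If $d_{\bar y}(u,v)\le13$, then the sketches of $u$ and $v$ match.*

*(C) If $u$ and $v$ are undamaged and their sketches match, then $d_{G-F}(u,v)\le6\kappa r$.*

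*Proof.* The bound on $\bar y$ is Lemma 2.4(i).

(A) If $u\ne x$, a ray of $u$ that contains $x$ has an edge incident to $x$. By Lemma 2.4(ii), the expected number of rays containing $x\notin X$ is at most $2\Delta+1\le3\Delta$. Hence $\sum_uq_x(u)\le192f\Delta/\omega$, and both bounds follow.

(B) The cost of a fixed path is affine in $y$, so the average of $d_{y^\theta}(u,v)$ is at most $d_{\bar y}(u,v)$. By Claim 3.1(iii) and convexity,
$$\mathrm{ov}(\mu_u,\mu_v)\ \ge\ \frac1\tau\sum_\theta N^{-d_{y^\theta}(u,v)}\ \ge\ N^{-d_{\bar y}(u,v)}\ \ge\ \omega .$$

(C) Call a ray *bad* if it meets $F$ or has length more than $3\kappa r$. The ray of an undamaged terminal $u$ is bad with probability at most
$$\frac{\omega}{64f}\sum_{x\in F}\bigl(q_x(u)+1\bigr)+n^{-2}\ \le\ \frac{\omega}{32}+\frac{\omega}{64}.$$
Since the sketches match, the rays of $u$ and $v$ can be coupled to have the same center with probability at least $\omega/8$. The probability that one of them is bad is at most $3\omega/32<\omega/8$. So, in some outcome, they have the same center and neither is bad. Together they form the required walk. ∎

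## 4. A hierarchy of terminals and its covers

### 4.1. The levels

**Construction.** Let $K=16\kappa\ln n$ and $\Delta=4K\kappa N$. Start with $T_0=V$. For $i=0,\dots,\kappa-1$, apply Lemma 3.2 to $T_i$, and denote the resulting vector $\bar y$ by $y_i$. Form $T_{i+1}$ by picking each $v\in V$ independently with probability $\min(1,Ky_i(v))$. Repeat the sampling until $|T_{i+1}|<|T_i|/N$. If $T_i$ is empty, set $y_i=0$ and $T_{i+1}=\emptyset$.

The expected size of a sample is at most $2K\kappa|T_i|/\Delta=|T_i|/(2N)$. Thus, each attempt succeeds with probability at least $1/2$. Since $N^\kappa=n$, the set $T_\kappa$ is empty.

The *level* of a vertex $v$ is the largest $i$ with $v\in T_i$. The sets $T_i$ need not be nested. For $0\le i<\kappa$, define
$$\mathrm{cost}_i(uv)=\frac{\ell(uv)}r+\sum_{m=i}^{\kappa-1}\bigl(y_m(u)+y_m(v)\bigr),$$
and let $d_i$ be the induced metric. Then $d_i\ge d_{y_i}$, and
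$$d_0\ge d_1\ge\dots\ge d_{\kappa-1}.$$

For an admissible $F$, the *damaged set* $F^+$ consists of $F$ and all the terminals that it damages, in any of the sets $T_i$. By Lemma 3.2(A),
$$|F^+|\le z:=f+\lceil192\kappa f\Delta/\omega\rceil=\widetilde O(fN^{14}).$$
Parts (B) and (C) of that lemma give the following.

**Corollary 4.1.** *If $F$ is admissible, $u,v\in T_i\setminus F^+$ and $d_i(u,v)\le13$, then $d_{G-F}(u,v)\le6\kappa r$.*

### 4.2. Moving between levels

Let $x\in V$ and $0\le i<j<\kappa$. An *$(x,i,j)$-path* starts at a vertex $u\in T_i$ with $d_i(x,u)\le5$, and ends in $T_j$.

**Lemma 4.2.** *In expected polynomial time, one can declare the triple $(x,i,j)$ to be wide or narrow, such that the following holds.*

*(A) If it is wide, then every set of at most $z$ vertices is avoided by some $(x,i,j)$-path $\pi$ with $\mathrm{cost}_j(\pi)\le3$.*

*(B) If it is narrow, one also gets a random set $H(x,i,j)$ of $O(z\log n)$ vertices. Any fixed $(x,i,j)$-path $\pi$ with $\mathrm{cost}_j(\pi)\le2$ avoids this set with probability at most $2n^{-8}$.*

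*Proof.* Given $y\in\mathbb R^V_{\ge0}$, find an $(x,i,j)$-path $\pi$ that minimizes $\mathrm{cost}_j(\pi)+y(\pi)$. If the minimum is at most $3$, we *select* $\pi$, and let $\lambda(y)$ be the indicator vector of its vertices. Otherwise, or if there is no such path, let $\lambda(y)=0$. Apply Lemma 2.4 with $U=V$, $\beta=3$, and $1/(8z)$ in place of $\Delta$. Then $\|\bar y\|_1\le48z$, and every vertex is on the selected path in at most $\tau/(4z)$ of the $\tau$ rounds.

Declare the triple wide if a path is selected in at least $\tau/2$ rounds. A set of at most $z$ vertices meets the selected path in at most $\tau/4$ rounds, which proves (A).

Otherwise, let $\pi$ be as in (B). In more than half of the rounds $y^\theta(\pi)>1$, and so $\bar y(\pi)>1/2$. Pick each vertex $v$ independently with probability $\min(1,16\bar y(v)\ln n)$. The sample misses $\pi$ with probability at most $n^{-8}$. Repeat until its size is at most $1536z\ln n$. This conditions on an event of probability at least $1/2$, which proves (B). ∎

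For a wide triple, set $H(x,i,j)=\emptyset$. A vertex $a$ is *$(i,j)$-linked* if $i=j$, or if $i<j$ and there is a wide triple $(x,i,j)$ with $d_i(a,x)\le3$.

**Lemma 4.3.** *Let $F$ be admissible and let $a$ be $(i,j)$-linked. Suppose that $w\in T_i\setminus F^+$ and $w'\in T_j\setminus F^+$ satisfy $d_i(a,w)\le2$ and $d_j(a,w')\le2$. Then $d_{G-F}(w,w')\le(12\kappa+3)r$.*

*Proof.* For $i=j$, this follows from Corollary 4.1. Otherwise, let $(x,i,j)$ be a wide triple with $d_i(a,x)\le3$. Since $|F^+|\le z$, some $(x,i,j)$-path with $\mathrm{cost}_j$ at most $3$ avoids $F^+$. Let it start at $u$ and end at $u'$. Going through $a$ and $x$, and using $d_j\le d_i$, we get
$$d_i(w,u)\le2+3+5\qquad\text{and}\qquad d_j(w',u')\le2+3+5+3=13 .$$
Corollary 4.1 applies to both pairs, and the path itself has length at most $3r$. ∎

**Definition 4.4.** The hierarchy is *good* for a path $Q$ if every subpath $R$ of $Q$, in either direction, satisfies the following.

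(P1) For $0\le m<\kappa$, if $R$ avoids $T_{m+1}$, then $y_m(R)\le1/(2\kappa)$.

(P2) If $R$ is an $(x,i,j)$-path for a narrow triple, and $\mathrm{cost}_j(R)\le2$, then $R$ meets $H(x,i,j)$.

**Lemma 4.5.** *The hierarchy is good for any fixed path with probability at least $1-4n^{-3}$.*

*Proof.* Condition on $y_m$, and suppose that $y_m(R)>1/(2\kappa)$. One sample misses $R$ with probability at most $e^{-K/(2\kappa)}=n^{-8}$. Hence $T_{m+1}$ misses it with probability at most $2n^{-8}$. Lemma 4.2(B) gives the same bound for each instance of (P2). There are at most $n^2(\kappa+n\kappa^2)\le2n^5$ instances in all. ∎

### 4.3. Entering the hierarchy

Let $\mathcal C_i$ be a cover of $(V,d_i)$ of radius $1/(4\kappa)$. Its clusters have diameter at most $1$.

Let $a\in X$ and $0\le h\le i<\kappa$. A terminal $w\in T_i$ is an *$(h,i)$-candidate* of $a$ if there is a path $\pi$, from $a$ to a neighbor $w^-$ of $w$, such that
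$$\mathrm{cost}_{h-1}(\pi)+\mathrm{cost}_i(w^-w)\le2. \tag{4.1}$$
For $h=0$, we require that $\pi$ consists of $a$ alone, and the first term is zero. The candidates can be found by a shortest path computation. Each satisfies $d_i(a,w)\le2$.

**Lemma 4.6.** *One can assign to each $(h,i)$-candidate $w$ of $a$ a list of at most $8\kappa+1$ clusters of $\mathcal C_{h-1}$, empty if $h=0$, such that:*

*(A) If $F$ is admissible, and avoids $w$ and the listed clusters, then $d_{G-F}(a,w)\le2r$.*

*(B) Every vertex $x$ of a listed cluster has $d_{h-1}(a,x)\le3$.*

*Proof.* For $h=0$, use the edge $aw$. Otherwise, scan $\pi$ starting from $a$. At each vertex not yet covered, list a cluster that contains its ball of radius $1/(4\kappa)$. The cost along $\pi$ between two consecutive such vertices exceeds $1/(4\kappa)$, so at most $8\kappa+1$ clusters are listed.

These clusters cover $\pi$, which gives (A). Each has diameter at most $1$ and contains a vertex of $\pi$, which gives (B). ∎

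## 5. From covers to labels

### 5.1. A test for a single scale

**Construction.** Let $\mathcal C_X$ be a cover of radius $r$ of the induced graph $G[X]$, with its original lengths. We refer to this cover, together with everything built in Section 4, as the *structure* for $(r,X)$.

The *card* of a vertex $a\in X$ contains:

(i) the names of the clusters of $\mathcal C_X$ that contain $a$;

(ii) the pairs $(i,j)$ for which $a$ is $(i,j)$-linked;

(iii) for each $h\le i$, an *entry* for each of $z+1$ distinct $(h,i)$-candidates of $a$, or for all of them if there are fewer.

An entry holds the name of the candidate $w$, the indices $h$ and $i$, the sketch of $w$ as a terminal of $T_i$, and its list from Lemma 4.6. We call it an *$i$-entry*. A card has $\widetilde O(z/\omega)=\widetilde O(fN^{27})$ bits.

The *record* of a vertex $x\notin X$ contains, for every $i$, its shadow in $T_i$ with the values $q_x$, and the names of the clusters of $\mathcal C_i$ that contain $x$. It also contains all the sets $H(x,i,j)$. The vertices of these shadows and sets are the *ports* of $x$. A record has $\widetilde O(fN^{14})$ bits.

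**The test.** We are given the cards of $a,b\in X$, and the records of the members of an admissible set $F$. The records determine $F^+$, and which clusters of the covers $\mathcal C_i$ meet $F$. Classify the entries of $a$, and likewise those of $b$, as follows.

- An entry is *intact* if its vertex is not in $F^+$.
- An intact entry is *open* if none of its listed clusters meets $F$.
- An intact $j$-entry is *reached* if, for some $i$, the vertex $a$ has an open $i$-entry and is $(i,j)$-linked.

The test *accepts* if $a$ and $b$ share a cluster of $\mathcal C_X$. It also accepts if, for some $j$, a reached $j$-entry of $a$ and a reached $j$-entry of $b$ have matching sketches.

**Analysis.**

**Lemma 5.1.** *If the test accepts, then $d_{G-F}(a,b)\le31\kappa r$.*

*Proof.* If $a$ and $b$ share a cluster of $\mathcal C_X$, their distance in $G[X]\subseteq G-F$ is at most $4\kappa r$.

Otherwise, by Lemma 4.6(A), the vertex of an open entry of $a$ is within distance $2r$ of $a$ in $G-F$. By Lemma 4.3, the vertex of a reached entry is within distance $(12\kappa+5)r$. The same holds for $b$. By Lemma 3.2(C), the two vertices with matching sketches are within distance $6\kappa r$ of each other. The total is at most $(30\kappa+10)r\le31\kappa r$. ∎

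**Lemma 5.2.** *Let $F$ be admissible, and let $Q$ be a path in $G-F$ of length at most $r$ between distinct vertices $a,b\in X$. Suppose that the hierarchy is good for $Q$, and that no interior vertex of $Q$ is a port of a member of $F$. Then the test accepts.*

*Proof.* If $Q$ is a single edge, then $a$ and $b$ share a cluster of $\mathcal C_X$. So assume that $Q$ has interior vertices, and let $j$ be their largest level. None of them is in $F^+$, since every vertex of $F^+\setminus F$ is a port of a member of $F$.

*Costs along $Q$.* Let $R$ be a subpath of the interior of $Q$ whose vertices have level at most $m$. By (P1), $y_m(R)\le1/(2\kappa)$. The vertices $a$ and $b$ have price zero, and a path pays for each vertex at most twice. Thus, $y_m$ contributes at most $1/\kappa$ to the cost of any path with vertices in $R\cup\{a,b\}$. The lengths contribute at most $1$. Summing over $m\ge j$, we get
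$$\mathrm{cost}_j(Q)\le2. \tag{5.1}$$

For $0\le h\le j$, let $v_h$ be the first interior vertex, starting from $a$, of level at least $h$. Let $i(h)$ be its level. We claim that $v_h$ is an $(h,i(h))$-candidate of $a$. Take $\pi$ to be the part of $Q$ before $v_h$. In (4.1), the vector $y_m$ occurs only for $m\ge h-1$, and it is evaluated at $v_h$ only for $m\ge i(h)$. So it is evaluated only at $a$ and on a subpath of the interior whose levels are at most $m$. Each $y_m$ therefore contributes at most $1/\kappa$, and (4.1) holds.

The card of $a$ lists either $z+1$ such candidates, or all of them, including $v_h\notin F^+$. In both cases,
$$\text{$a$ has an intact entry for an $(h,i(h))$-candidate, for every $h\le j$.} \tag{5.2}$$

*An open entry.* Now let $h$ be the smallest index below $j$ such that $d_h(a,x)\le3$ for some $x\in F$. If there is no such index, let $h=j$. Put $i=i(h)$, and consider the intact $i$-entry given by (5.2). If $h=0$, its list is empty. If $h\ge1$, every $x\in F$ has $d_{h-1}(a,x)>3$, so by Lemma 4.6(B) no listed cluster meets $F$. Hence this entry is open.

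*The vertex $a$ is $(i,j)$-linked.* This holds by definition if $i=j$, so assume that $i<j$. Then $h\le i<j$, and some $x\in F$ satisfies $d_i(a,x)\le d_h(a,x)\le3$. Since $v_h$ is an $(h,i)$-candidate, we have $v_h\in T_i$ and $d_i(x,v_h)\le5$.

The subpath of $Q$ from $v_h$ to $v_j$ is therefore an $(x,i,j)$-path. By (5.1), its $\mathrm{cost}_j$ is at most $2$. It lies in the interior of $Q$, so it contains no port of $x$, and in particular it avoids $H(x,i,j)$. By (P2), the triple $(x,i,j)$ is wide. Thus $a$ is $(i,j)$-linked.

*The two sides meet.* Since $i(j)=j$, (5.2) gives an intact $j$-entry of $a$, with some vertex $w$. By the last two steps, it is reached. Symmetrically, $b$ has a reached $j$-entry, with some vertex $w'$. By (5.1),
$$d_j(w,w')\le d_j(w,a)+d_j(a,b)+d_j(b,w')\le6 .$$
Their sketches match by Lemma 3.2(B), and the test accepts. ∎

### 5.2. The labeling

**Construction.** A *trial* consists of the following. Pick $\lceil3\log_2n\rceil$ independent, uniformly random colorings of $V$ with $4f$ colors. For each coloring, and each pair of colors (possibly equal), let $X$ be the set of vertices having one of these colors. For each such $X$, and each $r\in\{1,2,4,\dots,2^{\lceil\log_2\Phi\rceil}\}$, build a structure for $(r,X)$ using fresh randomness.

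The label of $x$ in this trial contains its name and colors, all its records, and all its cards. For every port $v$ of $x$, in any of the structures, it also contains the name, the colors and all the cards of $v$. It does not contain the records of $v$, so there is no recursion.

**Decoding.** Given a query $(s,t,F)$, call a vertex *known* if it is $s$, $t$, or a port of a member of $F$, and it is not in $F$. Build a graph on the known vertices as follows. For each pair $a,b$, and each structure $(r,X)$ with $a,b\in X$ and $F\cap X=\emptyset$, run the test. If it accepts, add an edge $ab$ of weight $31\kappa r$. Return the distance from $s$ to $t$ in this graph, which may be infinite.

**Analysis.**

**Lemma 5.3.** *In one trial, a label has $\widetilde O(f^5N^{41}\log^2\Phi)$ bits, and decoding takes time $N^{69}\,\mathrm{poly}(f,\log\Phi)$.*

*Proof.* There are $\widetilde O(f^2\log\Phi)$ structures. So the total size of the records of a vertex, and its number of ports, are $\widetilde O(f^3N^{14}\log\Phi)$. A vertex belongs to $X$ in $\widetilde O(f\log\Phi)$ structures, so its cards take $\widetilde O(f^2N^{27}\log\Phi)$ bits. Multiplying gives the label size.

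Up to factors polynomial in $f$ and $\log\Phi$, there are $N^{28}$ tests. Each compares $N^{28}$ pairs of sketches of length $N^{13}$. ∎

**Lemma 5.4.** *The value returned is always at least $d_{G-F}(s,t)$. For any fixed query, it is at most $62\kappa\, d_{G-F}(s,t)$ with probability at least $1/2$.*

*Proof.* The first claim follows from Lemma 5.1. For the second, we may assume that $s\ne t$ and that they are connected in $G-F$. Fix a shortest path $P$ between them in $G-F$.

Consider a subpath $Q$ of $P$ with endpoints $a\ne b$. In a random coloring, a given failure has the color of $a$ or of $b$ with probability at most $1/(2f)$. So, with probability at least $1/2$, no failure has either color. Hence, except with probability $n^{-3}$, one of the colorings yields a set $X$ that contains $a$ and $b$ and avoids $F$.

Assign to $Q$ the structure $(r,X)$ for the first such $X$, where $r$ is the power of two with $\ell(Q)\le r<2\ell(Q)$. By Lemma 4.5, its hierarchy is good for $Q$ except with probability $4n^{-3}$. There are at most $n^2$ subpaths. Thus, with probability at least $1-5/n\ge1/2$, every subpath is assigned a structure whose hierarchy is good for it.

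Assume that this happens, and cut $P$ at all its known vertices. Each piece $Q$ satisfies the conditions of Lemma 5.2 in its assigned structure. The decoder therefore joins its endpoints by an edge of weight at most $62\kappa\,\ell(Q)$. Summing over the pieces completes the proof. ∎

**Theorem 5.5.** *Let $G$ be an undirected graph with $n$ vertices and edge lengths in $[1,W]$, and let $\Phi=nW$. For all integers $k,f\ge1$, there is an $f$-failure labeling of $G$ with stretch $O(k)$, whose labels have*
$$\widetilde O\bigl(f^6\,n^{1/k}\log^2\Phi\bigr)$$
*bits. Decoding takes time $n^{1/k}\,\mathrm{poly}(f,\log\Phi)$. The labels are computed in expected polynomial time, and they are correct for all queries with probability at least $1-1/n$.*

*Proof.* We may assume that $f\le n$. We may also assume that $k\le\lceil\log_2n\rceil$, since $n^{1/k}\le2$ at that value. Set $\kappa=69k$, so that $N^{69}=n^{1/k}$.

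Concatenate the labels of $\lceil(2f+3)\log_2n\rceil$ independent trials, and return the smallest of their answers. By Lemma 5.4, a fixed query is answered with stretch at most $62\kappa$ except with probability $n^{-2f-3}$. There are at most $n^2(n+1)^f\le n^{2f+2}$ queries, so a union bound applies. The size and the decoding time follow from Lemma 5.3. Both uses of Lemma 2.4 take polynomially many rounds, and each round consists of shortest path computations. ∎

### 5.3. Applications

#### 5.3.1. Mixed failures

**Corollary 5.6.** *The bounds of Theorem 5.5 also hold if edges receive labels, and $F$ may contain both vertices and edges.*

*Proof.* Replace each edge $e$ by a path of two edges of length $\ell(e)$, whose middle vertex represents $e$. This doubles all distances, and the new graph has at most $n^2$ vertices. Apply Theorem 5.5 with parameter $2k$, and halve the answers. ∎

#### 5.3.2. Distance oracles

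**Corollary 5.7.** *There is an oracle of $\widetilde O(f^4n^{1+1/k}\log\Phi)$ bits that estimates distances under any $f$ vertex failures with stretch $O(k)$, in time $n^{1/k}\,\mathrm{poly}(f,\log\Phi)$.*

*Proof.* Store every card and every record once, and look up the cards of the ports during the query. By the proof of Lemma 5.3, this takes $\widetilde O(f^3N^{27}\log\Phi)$ bits per vertex in each of the $\widetilde O(f)$ trials. ∎

**Remark 5.8.** The stretch is optimal up to a constant factor, by the standard girth argument [TZ05]. For a fixed integer $\sigma$, there are graphs with $\Omega(n^{1+1/(\sigma+1)})$ edges and no cycle of length at most $\sigma+1$. Answers with stretch $\sigma$ distinguish all the subgraphs of such a graph. So some subgraph needs $\Omega(n^{1+1/(\sigma+1)})$ bits in total, even without failures. For fixed $k$, labels of size $n^{O(1/k)}$, or oracles of size $n^{1+O(1/k)}$, therefore have stretch $\Omega(k)$.

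## 6. Proof of the pricing lemma

We prove Lemma 2.4 by projected gradient steps, with the usual analysis [Zin03]. Let $M=n(2n+\Delta)^2$ and $\eta=2\beta/M$. Start with $y^1=0$, and set
$$g^\theta=\lambda(y^\theta)-\Delta\mathbf 1,\qquad y^{\theta+1}=\max\bigl(0,\ y^\theta+\eta g^\theta\bigr),$$
where the maximum is taken in each coordinate. Since $\|g^\theta\|_2^2\le M$, we have
$$\|y^{\theta+1}\|_2^2\ \le\ \|y^\theta\|_2^2+2\eta\langle y^\theta,g^\theta\rangle+\eta^2M\ \le\ \|y^\theta\|_2^2+2\eta\bigl(2\beta-\Delta\|y^\theta\|_1\bigr).$$
Summing over $\theta=1,\dots,\tau$ gives
$$0\ \le\ \|y^{\tau+1}\|_2^2\ \le\ 2\eta\tau\bigl(2\beta-\Delta\|\bar y\|_1\bigr).$$
This proves (i), and shows that each coordinate of $y^{\tau+1}$ is at most $\sqrt{4\eta\tau\beta}$. Also, $y^{\tau+1}\ge\eta\sum_\theta g^\theta$ in each coordinate. Hence, for every $v\in U$,
$$\frac1\tau\sum_\theta\lambda(y^\theta)_v\ \le\ \Delta+\frac{\sqrt{4\eta\tau\beta}}{\eta\tau}\ =\ \Delta+\sqrt{2M/\tau}\ \le\ 2\Delta ,$$
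which is (ii). ∎

## 7. Concluding remarks and open problems

**The constant in the stretch.** Our constant is large, and we did not try to optimize it. We do not know whether stretch close to $2k-1$ is possible with labels of size $n^{1/k}\,\mathrm{poly}(f,\log n)$.

**The dependence on the number of failures.** Three of the six factors of $f$ come from guessing the set $X$, and one from serving all queries at once. It would be interesting to obtain stretch $O(k)$ with a nearly linear dependence on $f$.

**Explicit constructions.** The labels of [HLRS26] are computed deterministically. Our construction is randomized, and we do not know how to verify its stretch in polynomial time.

## References

[ACGP16] I. Abraham, S. Chechik, C. Gavoille, and D. Peleg. Forbidden-set distance labels for graphs of bounded doubling dimension. *ACM Trans. Algorithms*, 2016.

[AP90] B. Awerbuch and D. Peleg. Sparse partitions. *FOCS*, 1990.

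[BCC+24] D. Bilò, S. Chechik, K. Choudhary, S. Cohen, T. Friedrich, S. Krogmann, and M. Schirneck. Approximate distance sensitivity oracles in subquadratic space. *TheoretiCS*, 2024.

[BDMS13] P. Bose, V. Dujmović, P. Morin, and M. Smid. Robust geometric spanners. *SIAM J. Comput.*, 2013.

[Bro97] A. Broder. On the resemblance and containment of documents. *Compression and Complexity of Sequences*, 1997.

[CLPR12] S. Chechik, M. Langberg, D. Peleg, and L. Roditty. $f$-sensitivity distance oracles and routing schemes. *Algorithmica*, 2012.

[CT07] B. Courcelle and A. Twigg. Compact forbidden-set routing. *STACS*, 2007.

[DGR21] R. Duan, Y. Gu, and H. Ren. Approximate distance oracles subject to multiple vertex failures. *SODA*, 2021.

[DK11] M. Dinitz and R. Krauthgamer. Fault-tolerant spanners: better and simpler. *PODC*, 2011.

[DP21] M. Dory and M. Parter. Fault-tolerant labeling and compact routing schemes. *PODC*, 2021.

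[HLRS26] B. Haeupler, Y. Long, A. Roeyskoe, and T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

[HMO21] S. Har-Peled, M. Mendel, and D. Oláh. Reliable spanners for metric spaces. *SoCG*, 2021. arXiv:2007.08738.

[HRG22] B. Haeupler, H. Räcke, and M. Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. *STOC*, 2022.

[KT02] J. Kleinberg and É. Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. *J. ACM*, 2002.

[Lon26] Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.

[LPS25] Y. Long, S. Pettie, and T. Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. *SODA*, 2025.

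[Pel00] D. Peleg. Proximity-preserving labeling schemes. *J. Graph Theory*, 2000.

[PPP24] M. Parter, A. Petruschka, and S. Pettie. Connectivity labeling and routing with multiple vertex failures. *STOC*, 2024.

[TZ05] M. Thorup and U. Zwick. Approximate distance oracles. *J. ACM*, 2005.

[Zin03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. *ICML*, 2003.

## A. Sketching the overlap

We prove Lemma 2.3 by correlated sampling [Bro97, KT02]. Let $T$ be the ground set. Draw a shared sequence of independent uniform points $(c,\alpha)\in T\times[0,1]$. The *sample* of a distribution $\mu$ is the element $c$ of the first point with $\alpha\le\mu(c)$. It is distributed according to $\mu$.

The samples of $\mu$ and $\nu$ agree with probability at most $\mathrm{ov}(\mu,\nu)$, as this holds for any coupling. They come from the same point with probability
$$\frac{\sum_c\min(\mu(c),\nu(c))}{\sum_c\max(\mu(c),\nu(c))}\ \ge\ \frac{\mathrm{ov}(\mu,\nu)}2 .$$

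The sketch of $\mu$ is the list of its samples in $m=\lceil100\,\omega^{-1}\ln n\rceil$ independent repetitions. Two sketches *match* if they agree in at least $m\omega/4$ positions. By Chernoff's inequality, a pair with overlap at least $\omega$ fails to match with probability at most $e^{-m\omega/16}$. A pair with overlap below $\omega/8$ matches with probability at most $e^{-m\omega/24}$. Both bounds are at most $n^{-4}$, so all pairs behave as required with probability at least $1-n^{-2}$. We check this by computing the overlaps, and repeat if necessary. ∎
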